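\documentclass[leqno]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lm}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{co}{Corollary}[section]
\newtheorem{con}{Conjecture}[section]
\newenvironment{proof}[1][Proof]{\par\noindent\textbf{#1:} }{\hfill$\Box$\par\medskip}
\newenvironment{remark}{\par\noindent\textbf{Remark:} }{\hfill$\Box$\par\medskip}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{CP}^n}
\newcommand{\X}{\mathcal{X}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Mb}{\overline{\mathfrak{M}}}
\newcommand{\WP}{\mathrm{WP}}
\newcommand{\KE}{\mathrm{KE}}
\newcommand{\FS}{\mathrm{FS}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\sz}{\mathrm{size}}

\begin{document}
\title{\bf Strict positivity of the Weil--Petersson current}
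\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Weil--Petersson current on the moduli space of stable varieties has continuous local potentials and dominates a K\"ahler form, on every component and up to the boundary. This settles a conjecture of Song, Sturm and Wang.
\end{abstract}

\tableofcontents

\section{Introduction}

A {\em stable $n$-variety} is a connected complex projective variety $X$ of pure dimension $n$, with semi-log canonical singularities and $K_X$ ample. It may be non-normal or reducible. Stable $n$-varieties with $K_X^n=V$ have a projective coarse moduli space $\Mb$, the KSB moduli space (c.f. \cite{K2}), which we give its reduced structure. By the theorem of Aubin and Yau, extended by Berman and Guenancia \cite{BG}, each of them carries a canonical K\"ahler--Einstein metric. These metrics induce a Hermitian metric $h_\WP$ on the CM $\mathbb{Q}$-line bundle over $\Mb$ (see \S2.3). Along a family of smooth varieties, the curvature $\omega_\WP$ of $h_\WP$ is, up to a constant factor, the Weil--Petersson metric, i.e. the $L^2$-metric on harmonic Kodaira--Spencer forms (\cite{FS}, \cite{Sch}). We ask whether $\omega_\WP$ stays positive definite when the varieties become singular. The question matters for three reasons.
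\begin{itemize}
\item[(i)] Near a non-klt variety, parts of the K\"ahler--Einstein manifolds collapse and move off to infinite distance. A lower bound for $\omega_\WP$ says that the $L^2$-norm still detects every deformation, uniformly.
\item[(ii)] In dimension $n\geq2$, whole components of $\Mb$ may consist of singular varieties. On them the Hodge theory that defines the classical metric is not available.
\item[(iii)] For $n=1$, strict positivity is the basis of Wolpert's analytic proof that the Deligne--Mumford space is projective \cite{W}.
\end{itemize}

For curves, \cite{W} shows that $\omega_\WP$ is a K\"ahler current with continuous potentials. In higher dimensions, Schumacher \cite{Sch} extended the Weil--Petersson metric of smooth varieties to a compactification as a positive current. Song, Sturm and Wang showed that on the closure in $\Mb$ of the locus of smooth varieties its potentials are bounded \cite{SSW1} and continuous \cite{SSW2}. The corresponding continuity theorem for smoothable Fano varieties is in \cite{LWX}. Patakfalvi and Xu \cite{PX} proved algebraically that the CM line bundle is ample; this concerns the class of $\omega_\WP$ and gives no lower bound for the current. The following conjecture is stated in the introduction of \cite{SSW2}.

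\begin{con}[Song--Sturm--Wang]\label{conj}
The Weil--Petersson current can be defined on the moduli space of canonically polarized varieties with klt singularities, and it extends to the KSB compactification as a K\"ahler current with continuous local potentials.
\end{con}

We prove this without the klt hypothesis.

\begin{theorem}\label{t1}
The metric $h_\WP$ is continuous on $\Mb$. If $\omega_\FS$ is the Fubini--Study form of any projective embedding of $\Mb$, there is $c>0$ such that
\[
\omega_\WP\geq c\,\omega_\FS\quad\mbox{on }\Mb .
\]
In particular, Conjecture \ref{conj} is true.
\end{theorem}

The inequality means that the difference of local potentials is pluri-subharmonic (psh). To our knowledge, for $n\geq2$ it is new even on the components whose general member is smooth.

Theorem \ref{t1} follows from two results on stable families. Their bases are reduced algebraic varieties, possibly singular or reducible, and no fibre is assumed to be smooth or normal. Our first goal is continuity.

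\begin{theorem}\label{t2}
Let $\pi:\X\rightarrow B$ be a stable family. On the open set where $\pi$ is smooth, the fibrewise K\"ahler--Einstein volume forms define a continuous semipositive metric on $K_{\X/B}$. The local potentials of $h_\WP$ on $B$ are continuous and psh.
\end{theorem}

When the general fibre is smooth, this is due to \cite{Sch}, \cite{Ts} and \cite{SSW2}. Semipositivity of singular fibrewise K\"ahler--Einstein metrics is also the subject of \cite{Gu}, \cite{CGP} and \cite{LPWZ}. We do not regard that part as the new point, but we prove it in the generality that we need. Our second and main goal is strict positivity.

\begin{theorem}\label{t3}
Let $\pi:\X\rightarrow B\subset\C^d$ be a stable family and $b\in B$. Assume that no non-zero vector in the Zariski tangent space $T_bB$ induces the trivial first order deformation of $X_b$. If $\psi$ is a local potential of $h_\WP$, then $\psi-c|t|^2$ is psh near $b$ for some $c>0$.
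\end{theorem}

On the smooth fibres this is a uniform elliptic estimate.

\begin{co}\label{c1}
In the situation of Theorem \ref{t3}, there is $c>0$ with the following property. Let $t$ be a smooth point of $B$ near $b$ such that $X_t$ is smooth, with K\"ahler--Einstein form $\omega_t$. Then for all $\xi\in T_tB$ the harmonic Kodaira--Spencer form $\mathrm{KS}(\xi)$ satisfies
\[
\int_{X_t}|\mathrm{KS}(\xi)|^2\omega_t^n\geq c|\xi|^2 .
\]
\end{co}

\begin{remark}
With Richberg's smoothing theorem and Grauert's ampleness criterion, Theorems \ref{t2} and \ref{t3} give an analytic proof of the ampleness in \cite{PX}, along the lines of \cite{W}. We treat stable varieties only, and make no claim about pairs with a boundary divisor.
\end{remark}

Our starting point is the method of Ruan and Zhang \cite{RZ} for smoothings of Calabi--Yau varieties. They present the fibres as branched coverings of one fixed space, and show that uniform integrability of the Jacobian (their condition (1.1)) makes Ko\l odziej's estimate uniform in the family. That condition fails at non-klt singularities. We show that a logarithmic version of it holds in every stable family, and use the coverings also to identify large parts of nearby fibres holomorphically.

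The resulting estimate shows that pluricanonical forms vanishing on the singular locus are uniformly bounded in the K\"ahler--Einstein norm. By optimal $L^2$-extension, the horizontal derivative of such a form is then holomorphic up to an error controlled by $\omega_\WP$. For smooth families this inequality can be read off from Berndtsson's curvature formula \cite{Be}. If strict positivity failed, a limit of these derivatives would be a rational derivation on the central fibre, and we show that it would trivialize a non-trivial deformation.

The background is collected in \S2, and \S3 contains the uniform estimates. Theorem \ref{t2} is proved in \S4. Theorem \ref{t3}, Theorem \ref{t1} and Corollary \ref{c1} are proved in \S5.

\section{Preliminary}

We write $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$ and $\theta_u=\theta+dd^cu$, and $\Delta_r\subset\C$ is the disc of radius $r$. An upper semi-continuous function on a reduced complex space is psh if and only if it is subharmonic, or $\equiv-\infty$, on every holomorphic disc \cite{FN}.

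\subsection{Stable varieties}

We use the following facts from \cite[Chapters 4 and 5]{K1} and \cite{K2}. A stable variety $X$ is reduced and $S_2$. Outside a closed set of codimension $2$, it is smooth or analytically isomorphic to $\{xy=0\}\subset\C^{n+1}$; we call the latter points {\em nodes}. Let $X^\nu$ be the normalization, $D\subset X^\nu$ the conductor, and $D^\nu$ the normalization of $D$. Exchanging the two branches at the nodes defines an involution $\iota$ of $D^\nu$ over $X$. There is an effective $\mathbb{Q}$-divisor $\Diff$ such that $(D^\nu,\Diff)$ is log canonical. If $m$ is even and $mK_X$ is Cartier, the Poincar\'e residue identifies the pull-back of $\OO(mK_X)$ with $\OO(m(K_{D^\nu}+\Diff))$. Both $X$ and $(D^\nu,\Diff)$ have finite automorphism groups (c.f. \cite[\S5]{KP}).

A {\em stable family} is a flat projective morphism $\pi:\X\rightarrow B$ with stable fibres $X_t$, such that all reflexive powers $\omega^{[k]}_{\X/B}$ are flat and commute with base change. If $B$ is a smooth curve, every pair $(\X,X_t)$ is semi-log canonical. Stable families with given $n$ and $V$ form a proper Deligne--Mumford stack.

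\subsection{Branched coverings}

From now on $B\subset\C^d$ is affine, $b\in B$, and $N$ is the intersection of $B$ with a small closed ball around $b$. We shrink $B$ and $N$ when convenient. Positive constants $C,c$ are independent of $t\in N$.

Fix an even $m$ such that $L=\omega_{\X/B}^{[m]}$ is a very ample line bundle, and take general sections $s_0,\dots,s_n$ of $L$. They have no common zero on $X_b$, so we may assume that they have none on $\X$. The map
\[
p=[s_0:\cdots:s_n]:\X\rightarrow\PP
\]
is finite of degree $m^nV$ on each fibre. Let $h$ be the pulled back Fubini--Study metric on $L$, and put
\[
\theta=\frac1m\,p^*\omega_\FS,\qquad \mu_t=\Big(\sum|s_i|^2\Big)^{1/m}.
\]
Thus $\mu_t$ is a volume form on the smooth part of $X_t$, and $\theta^{n+1}=0$. The Jacobian of $p$ defines
\[
\sigma=\Big(\sum_i(-1)^is_i\,ds_0\wedge\cdots\wedge\widehat{ds_i}\wedge\cdots\wedge ds_n\Big)^{\otimes m}\in H^0(\X,L^\kappa),\qquad\kappa=m(n+1)+1 .
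\]
Let $\X^*=\{\sigma\neq0\}$, $X_t^*=X_t\cap\X^*$ and $q=3n+3$. Define
\[
v=v_0-\frac1{m\kappa}\log|\sigma|_h^2,
\]
where the constant $v_0$ is chosen so that $v\geq2q$ over $N$. The sets $\{v\leq R\}\cap\pi^{-1}(N)$ are compact, $-v$ is $\theta$-psh, and on $\X^*$
\begin{equation}\label{basic}
dd^cv=\theta,\qquad \mu_t=c_0e^{\kappa v}\theta^n|_{X_t},
\end{equation}
for a constant $c_0>0$.

\begin{lm}\label{cover}
\begin{itemize}
\item[(i)] $X_t^*$ is dense in $X_t$, and $(p,\pi):\X^*\rightarrow\PP\times B$ is \'etale.
\item[(ii)] For a relatively compact open set $W\subset X_{t_0}^*$, there are a neighborhood $N'$ of $t_0$ and a holomorphic open embedding $F:W\times N'\rightarrow\X^*$ over $N'$ with $F_{t_0}={\rm Id}$ and $p\circ F_t=p$.
\item[(iii)] A holomorphic section $u$ of $L^k$ on $X_t^*$ with $\int|u|_h^2\mu_t<\infty$ extends to $X_t$.
\end{itemize}
\end{lm}

\begin{proof}
A finite map is generically \'etale, which gives density. The section $\sigma$ vanishes at nodes, so $X_t^*$ is normal by Serre's criterion. On it $p$ is unramified in codimension one, hence \'etale by purity of the branch locus. Flatness of $\pi$ gives (i). Both $X_{t_0}^*\times B$ and $\X^*$ are \'etale over $\PP\times B$, so the identity of $X_{t_0}^*$ extends uniquely near each compact set. This is (ii).

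In (iii), $u$ extends over the smooth points of $X_t$ because it is locally $L^2$. On the branch $\{y=0\}$ of a node, $\mu_t$ is comparable to $|x^{-1}dx\wedge dz|^2$. So $u$ extends to both branches and vanishes on their intersection. It is therefore regular in codimension one, and $X_t$ is $S_2$.
\end{proof}

Fix concentric balls $Q\subset\subset Q'$ in the chart of $\PP$ with coordinates $z_\alpha=s_\alpha/s_0$, such that $\overline{Q'}$ misses $p(X_b\setminus X_b^*)$. Let $\Omega\subset\subset\Omega'$ be their preimages in $X_b$. These are disjoint unions of balls, and they meet every component of $X_b$. For $N$ small, $F$ identifies $\Omega'\times N$ with $p^{-1}(Q')\cap\pi^{-1}(N)$, and $v$ is bounded there.

If $u$ is $\theta$-psh and bounded above on $X_t^*$, then
\begin{equation}\label{sup}
\sup_{X_t^*}u\leq\sup_{\Omega\times\{t\}}u+C .
\end{equation}
Indeed, the maximum of $u$ over the fibres of $p$ extends across the branch locus to a $\frac1m\omega_\FS$-psh function on $\PP$. Such functions, normalized to have supremum $0$, form a compact subset of $L^1(\PP)$.

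\subsection{Monge--Amp\`ere equations and the Weil--Petersson potential}

A $\theta$-psh function on $X_t^*$ that is bounded above extends to a resolution of $X_t$. There $\theta$ is semipositive, and big on each component, so pluripotential theory on compact K\"ahler manifolds applies. Products of currents on $X_t^*$ are taken in the sense of \cite{BT}.

\begin{theorem}[\cite{BG}]
There is a unique $\theta$-psh function $\varphi_t$ of finite energy on the normalization of $X_t$ such that
\[
\omega_t^n=e^{\varphi_t}\mu_t,\qquad\omega_t=\theta+dd^c\varphi_t .
\]
On the smooth part of $X_t$, the function $\varphi_t$ is smooth and $\omega_t$ is a K\"ahler--Einstein form of total volume $V$.
\end{theorem}

We write $\varphi$ for the function on $\X^*$ that restricts to $\varphi_t$ on each fibre. For a section $U$ of $L^k$ we put $|U|^2_\KE=|U|_h^2e^{-mk\varphi}$. Since $\varphi_t$ has full mass, the comparison principle \cite[Corollary 2.3]{BEGZ} gives
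\begin{equation}\label{comp}
\int_{\{\varphi_t<u\}}\theta_u^n\leq\int_{\{\varphi_t<u\}}\omega_t^n
\end{equation}
for every continuous $\theta$-psh function $u$ on $X_t^*$ that is bounded above.

\begin{theorem}[\cite{Ko}]\label{kol}
Let $\omega_0$ be a K\"ahler form on $\PP$. Let $f\geq0$ satisfy $\int f\omega_0^n=\int\omega_0^n$ and $\int f\log^{n+1}(2+f)\,\omega_0^n\leq C_1$. Then $(\omega_0+dd^c\zeta)^n=f\omega_0^n$ has a continuous $\omega_0$-psh solution with $-C\leq\zeta\leq0$, where $C$ depends only on $\omega_0$ and $C_1$.
\end{theorem}

The mixed energy of $\theta$-psh functions $u_0,\dots,u_n$ on $X_t^*$ is
\begin{equation}\label{energy}
\E_t(u_0,\dots,u_n)=\sum_{j=0}^n\int_{X_t^*}u_j\,\theta_{u_0}\wedge\cdots\wedge\theta_{u_{j-1}}\wedge\theta^{n-j}.
\end{equation}
For bounded functions it is symmetric, by integration by parts. Put
\[
\psi(t)=\E_t(\varphi_t,\dots,\varphi_t).
\]

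The CM $\mathbb{Q}$-line bundle is $m^{-n-1}$ times the Deligne pairing $\langle L,\dots,L\rangle$ of $n+1$ copies of $L$, and it descends to $\Mb$ (c.f. \cite{PX}, \cite{BE}). By definition, $h_\WP$ comes from the Deligne metric of $he^{-m\varphi}$, i.e.
\[
\|\cdot\|^2_\WP=\|\cdot\|_h^2\,e^{-m^{n+1}\psi}.
\]
By the change of metric formula, this does not depend on $h$, and it is invariant under isomorphisms of fibres. The symbol $\langle s_0,\dots,s_n\rangle$ is a local generator. By the projection formula, $\log\|\langle s_0,\dots,s_n\rangle\|_h$ is $m^nV$ times the same quantity for $\PP$, hence constant. So $\psi$ is, up to a constant, a local potential of $h_\WP$.

\subsection{$L^2$-extension and Bergman kernels}

\begin{theorem}[\cite{Bl}, \cite{GuZ}]\label{OT}
Let $W\rightarrow\Delta_r$ be a holomorphic submersion from a Stein manifold, and let $\mathcal L$ be a line bundle on $W$ with a psh metric. Every $L^2$ holomorphic section $u$ of $K_{W_0}\otimes\mathcal L$ extends to a holomorphic section $U$ of $K_{W/\Delta_r}\otimes\mathcal L$ such that the mean value over $\Delta_r$ of $\|U\|^2_{L^2(W_\tau)}$ is at most $\|u\|^2_{L^2(W_0)}$. Consequently the fibrewise Bergman kernels define a psh metric on $K_{W/\Delta_r}\otimes\mathcal L$.
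\end{theorem}

The last assertion is Berndtsson's theorem, which is deduced from the first in \cite{GuZ}. For $l=mk$ and a locally bounded function $\Theta$ on $X_t^*$, define
\[
\T_l\Theta(x)=\frac1l\log\Big(\frac{n!}{l^n}\sup\Big\{|u|_h^2(x):u\in H^0(X_t^*,L^k),\ \int|u|_h^2e^{-(l-1)\Theta}\mu_t\leq1\Big\}\Big).
\]
The operator $\T_l$ is monotone, and $\T_l(\Theta-c)=\T_l\Theta-(1-1/l)c$ for constants $c$. If $\Theta$ is smooth and $\theta_\Theta>0$, the leading term of the Bergman kernel (c.f. \cite{Ti}) gives
\begin{equation}\label{berg}
\T_l\Theta=\Theta+\frac1l\Big(\log\frac{\theta_\Theta^n}{e^\Theta\mu_t}+o(1)\Big),\qquad l\rightarrow\infty .
\end{equation}
Here the upper bound is the sub-mean value inequality on a ball of radius $l^{-1/2}\log l$. For the lower bound, one cuts off a Gaussian section on that ball and corrects it by the $L^2$-estimate for $(n,1)$-forms. That estimate holds for any K\"ahler metric on the Stein manifold $X_t^*$ \cite{De}. So the error at a point depends only on a $C^3$-bound for the weight, and a lower bound for its Levi form, on a fixed coordinate ball around the point.

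\section{A priori estimates}

\subsection{An estimate for the Jacobian}

The next proposition takes the place of condition (1.1) of \cite{RZ}.

\begin{prop}\label{vol}
For all $t\in N$ and $R\geq1$, we have $\mu_t(\{v\leq R\})\leq CR^{2n+1}$. In particular,
\begin{equation}\label{int}
\int_{X_t^*}v^{-2n-2}\mu_t\leq C,\qquad\int_{X_t^*}v\,\theta^n\leq C .
\end{equation}
\end{prop}

To reduce this to one parameter, we replace the Lebesgue measure $|S|$ of a semi-algebraic set $S\subset[-1,1]^j$ by a semi-algebraic quantity. (Finer results on such volumes are in \cite{CLR}.) For $j=0$, let $\sz(S)$ be the cardinality of $S$. For $j\geq1$, let $S_x$ be the slice with first coordinate $x$, and let $\sz(S)$ be the supremum of $\alpha|J|$ over all $\alpha\geq0$ and intervals $J\subset[-1,1]$ such that $\sz(S_x)\geq\alpha$ for every $x\in J$.

\begin{lm}\label{size}
In a semi-algebraic family of sets, $\sz(S)$ is a semi-algebraic function of the parameters, and $\sz(S)\leq|S|$. If $\delta>0$ and $\sz(S)\leq\delta$, then $|S|\leq C\delta(1+|\log\delta|)^j$, where $C$ depends only on the family.
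\end{lm}

\begin{proof}
The first two claims follow from the Tarski--Seidenberg and Fubini theorems. We prove the last by induction on $j$. The slices with $\sz(S_x)\leq\delta$ contribute at most $C\delta(1+|\log\delta|)^{j-1}$ to $|S|$. The set $\{x:\sz(S_x)>\alpha\}$ has a bounded number of components, each of length at most $\delta/\alpha$. Hence, for each $\alpha=2^i\delta\leq2^j$ with $i\geq0$, the slices with $\alpha<\sz(S_x)\leq2\alpha$ also contribute at most $C\delta(1+|\log\delta|)^{j-1}$. There are $O(1+|\log\delta|)$ such $i$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{vol}]
First let the base be a smooth curve with local coordinate $s$. We claim that for small $s\neq0$,
\begin{equation}\label{curve}
\mu_s(\{v\leq R\})\leq C\big(R+\big|\log|s|\big|\big)^n .
\end{equation}
Take a log resolution which is an isomorphism over $\X^*$, and let $E$ be the reduced preimage of $X_0\cup\{\sigma=0\}$. Cover the central fibre by finitely many charts in which $E=\{w_0\cdots w_j=0\}$ and $s=\prod w_i^{b_i}$ with $b_0>0$. Since $(\X,X_0)$ is semi-log canonical,
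\[
\mu_s\leq C\Big|\frac{dw_1}{w_1}\wedge\cdots\wedge\frac{dw_j}{w_j}\wedge dw_{j+1}\wedge\cdots\wedge dw_n\Big|^2 .
\]
Let $i\leq j$. On $X_s\cap\{v\leq R\}$ we have $|w_i|\geq c|s|$ if $b_i>0$. If $b_i=0$, then $\sigma$ vanishes on $\{w_i=0\}$, so $|w_i|\geq e^{-CR}$. Integration gives (\ref{curve}).

For a general base and $\lambda\geq1$, let $P_{t,\lambda}=X_t\cap\{\lambda<e^{\kappa v}\leq2\lambda\}$. The cubes $[-1,1]^{2n}$ in the standard charts cover $\PP$. Let $S_{t,\lambda}$ be the part of $p(P_{t,\lambda})$ in one of them. By (\ref{basic}), $\mu_t(P_{t,\lambda})$ is comparable to the sum of $\lambda|S_{t,\lambda}|$ over the cubes.

Suppose that $\lambda\,\sz(S_{t,\lambda})$ is unbounded on $N\times[1,\infty)$. Apply the Nash curve selection lemma \cite[\S8.1]{BCR} to the set of triples $(t,\lambda^{-1},(\lambda\,\sz(S_{t,\lambda}))^{-1})$. We obtain a Nash arc $t(s)$, $0\leq s<\epsilon$, and a function $\lambda(s)\leq s^{-C}$ with
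\[
\lambda(s)\,\sz(S_{t(s),\lambda(s)})\geq c/s .
\]
The coordinates of $t(s)$ are convergent algebraic power series. So the arc extends to a morphism to $B$ from a smooth algebraic curve with local coordinate $s$. Applying (\ref{curve}) to the pulled back family, with $R=C|\log s|$, gives $c/s\leq C|\log s|^n$. This is false for small $s$.

Thus $\sz(S_{t,\lambda})\leq C/\lambda$, and Lemma \ref{size} gives $\mu_t(P_{t,\lambda})\leq C(1+\log\lambda)^{2n}$. Summing over $\lambda=2^i$ proves the proposition.
\end{proof}

\subsection{An estimate for K\"ahler--Einstein potentials}

Bounds of the following type appear in \cite{DGG} for one-parameter families, and in \cite{SSW2} for families with smooth general fibre. We obtain them in general by solving a single equation on the target of the coverings.

\begin{prop}\label{C0}
There is $C>0$ such that on $\X^*\cap\pi^{-1}(N)$,
\[
\underline\varphi:=-q\log v-C\leq\varphi\leq C .
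\]
The function $\underline\varphi$ is $\theta$-psh on the total space.
\end{prop}

\begin{proof}
On each ball of $\Omega'\times\{t\}$, the Ahlfors--Schwarz lemma bounds $\omega_t^n$ by a fixed multiple of the Poincar\'e volume form. So $\varphi\leq C$ on $\Omega\times N$, and (\ref{sup}) gives the upper bound.

By (\ref{basic}) and $v\geq2q$, we have $dd^c(-q\log v)\geq-\theta/2$. Off the branch locus in $\PP$, let $f_t$ be the maximum of $v^{-q}e^{\kappa v}$ over the fibres of $p|_{X_t}$. Then $f_t\geq c$, and by (\ref{int}),
\[
\int_{\PP}f_t\log^{n+1}(2+f_t)\,\omega_\FS^n\leq C\int_{X_t^*}v^{n+1-q}\mu_t\leq C .
\]
Theorem \ref{kol} gives a continuous $\zeta_t$ with $-C\leq\zeta_t\leq0$ and $(\frac1{2m}\omega_\FS+dd^c\zeta_t)^n\geq cf_t\,\omega_\FS^n$. For a large constant $C_1$, the function $u=-q\log v+\zeta_t\circ p-C_1$ satisfies
\[
\theta_u^n\geq\big(\tfrac12\theta+dd^c(\zeta_t\circ p)\big)^n\geq cv^{-q}\mu_t\geq e^u\mu_t
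\]
on $X_t^*$. By (\ref{comp}), $\int_{\{\varphi_t<u\}}(e^u-e^{\varphi_t})\mu_t\leq0$. So the open set $\{\varphi_t<u\}$ is empty.
\end{proof}

Let $\Sigma\subset\X$ be the closed set where $\pi$ is not smooth, let $\I$ be its radical ideal sheaf, and put $I_k=H^0(\X,\I\otimes L^k)$. By Lemma \ref{cover}, $\sigma\in I_\kappa$.

\begin{co}\label{bounded}
For each $U\in I_k$, the function $|U|_\KE$ is bounded on $\X^*\cap\pi^{-1}(N)$.
\end{co}

\begin{proof}
Given $x\notin\Sigma$, a general choice of $s_0,\dots,s_n$ has $\sigma(x)\neq0$. So there are finitely many choices whose Jacobians $\sigma_i$ have no common zero outside $\Sigma$. Let $v_i$ be the corresponding functions and $v'=\min v_i$. The corresponding potentials differ from $\varphi$ by bounded functions. Hence Proposition \ref{C0} gives $e^{-\varphi}\leq C(v')^q$ when $N$ is small. By the Nullstellensatz, a power of $U$ lies locally in the ideal generated by the $\sigma_i$. So $|U|_h\leq Ce^{-cv'}$, and the claim follows.
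\end{proof}

\subsection{Estimates concerning the energy}

Fix $a\geq1$. We consider continuous functions $u$ on $\X^*$, over $N$ or over a disc mapping to $N$, which are $\theta$-psh on each fibre and satisfy
\begin{equation}\label{class}
-a\log v\leq u\leq a .
\end{equation}
For large $R$, put
\begin{equation}\label{trunc}
A=a\log R,\qquad\eta=\frac{6A}R,\qquad u^R=\max\{(1-\eta)u-\eta v,\,-2A\}.
\end{equation}
We have $\theta+dd^c((1-\eta)u-\eta v)=(1-\eta)\theta_u$. So $u^R$ is bounded and $\theta$-psh on the fibres, and it is $\theta$-psh on the total space if $u$ is. It equals $-2A$ on $\{v\geq R/2\}$.

\begin{prop}\label{en}
Let $u_0,\dots,u_n$ be as above, and put $\E(t)=\E_t(u_0,\dots,u_n)$.
\begin{itemize}
\item[(i)] The integrals in (\ref{energy}) converge absolutely, and $\E$ is continuous.
\item[(ii)] Let the base be a disc, and let the $u_j$ be $\theta$-psh on $\X^*$. Then $\E$ is subharmonic, and for every open $W\subset\subset\X^*$,
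\[
dd^c\E\geq\pi_*\big(\mathbf 1_W\,\theta_{u_0}\wedge\cdots\wedge\theta_{u_n}\big).
\]
\end{itemize}
\end{prop}

\begin{proof}
Let $T$ be a product of $n$ currents $\theta_u$ on $X_t^*$, each with $|u|\leq2A$. It has mass $V$. Since $-v$ is $\theta$-psh, the Chern--Levine--Nirenberg inequality (c.f. \cite{GZ}) and (\ref{int}) give
\begin{equation}\label{CLN}
\int vT\leq\int v\,\theta^n+4nAV\leq CA .
\end{equation}
Put $\hat u_j=\max\{u_j,-2A\}$, which equals $u_j$ near $\{v\leq R\}$. By (\ref{CLN}), each measure $T'$ occurring in (\ref{energy}) satisfies $T'(\{R/2<v\leq R\})\leq CR^{-1}\log R$ for all large $R$. Summing over dyadic shells gives
\[
\int_{\{v>R\}}\log v\;T'\leq CA^2/R .
\]
This proves absolute convergence. Together with (\ref{CLN}), it also shows that replacing all $u_j$ by $\hat u_j$ changes $\E$ by at most $CA^2/R$.

Next, $|\hat u_j-u_j^R|\leq\eta|u_j+v|\leq C\eta v$. By symmetry, replacing one argument $\hat u_j$ by $u_j^R$ changes the energy by $\int(u_j^R-\hat u_j)T$, with $T$ as in (\ref{CLN}). Hence, uniformly in $t$,
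\begin{equation}\label{approx}
|\E(t)-\E_t(u_0^R,\dots,u_n^R)|\leq CR^{-1}\log^2R .
\end{equation}

Adding $2A$ to every $u_j^R$ changes the energy by a constant, and makes the supports proper over the base. By Lemma \ref{cover}(ii) and the continuity of Monge--Amp\`ere products under uniform limits, $\E_t(u_0^R,\dots,u_n^R)$ is continuous in $t$. This proves (i).

In case (ii), local smoothing shows that the fibre integrals of these properly supported currents agree with their direct images. Apply $dd^c$. The sum telescopes and $\theta^{n+1}=0$, so
\[
dd^c\E_t(u_0^R,\dots,u_n^R)=\pi_*\big(\theta_{u_0^R}\wedge\cdots\wedge\theta_{u_n^R}\big)\geq0 .
\]
On $W$ we have $\theta_{u_j^R}=(1-\eta)\theta_{u_j}$ for large $R$. Letting $R\rightarrow\infty$ and using (\ref{approx}) gives (ii).
\end{proof}

\section{Continuity of the Weil--Petersson potential}

By Proposition \ref{C0}, $\varphi$ satisfies the bounds (\ref{class}) for some $a$. To apply Proposition \ref{en}, we show that $\varphi$ is continuous and $\theta$-psh on the total space.

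\begin{prop}\label{cont}
Let $t_0\in N$, and let $F$ be as in Lemma \ref{cover}(ii). Then $\varphi_t\circ F_t\rightarrow\varphi_{t_0}$ in $C^\infty$ on compact subsets of $X_{t_0}^*$ as $t\rightarrow t_0$.
\end{prop}

\begin{proof}
Take $R$ large, $\eta$ as in (\ref{trunc}), and $W=X_{t_0}\cap\{v\leq R\}$. We use $F_t$ to regard $\varphi_t$, $\omega_t$ and $v_t=v|_{X_t}$ as objects near $W$. Note that $F_t^*\theta=\theta$. Let $t,t'$ be so close to $t_0$ that $v_t$ and $v_{t'}$ are within $\eta$ of $v_{t_0}$ on $W$. Consider
\[
f=(1-\eta)\varphi_t-\eta v_t-\varphi_{t'} .
\]
On $\partial W$ we have $f\leq a-\eta(R-1)+a\log(R+1)<0$. At an interior maximum, $(1-\eta)\omega_t\leq\omega_{t'}$, so by (\ref{basic}),
\[
(1-\eta)^ne^{\varphi_t+\kappa v_t}\leq e^{\varphi_{t'}+\kappa v_{t'}} .
\]
Thus $\varphi_t-\varphi_{t'}\leq C\eta$ at that point. Since $\varphi+v\geq-C$, it follows that $f\leq C\eta$ on $W$. Exchanging $t$ and $t'$, we get $|\varphi_t-\varphi_{t'}|\leq C\eta v_{t_0}$ on $W$, with $C$ independent of $R$. As $\eta\rightarrow0$ when $R\rightarrow\infty$, the convergence is locally uniform.

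Savin's small perturbation theorem \cite{Sa} says that a solution of a smooth elliptic equation which is $C^0$-close to a given smooth solution is $C^{2,\alpha}$-close to it on smaller balls. (It is used in the same way in \cite{Li}.) We apply it to the local weights $H=\log(\omega_t^n/|dz|^2)$, which all solve
\begin{equation}\label{local}
\det(H_{\alpha\bar\beta})=c_ne^H .
\end{equation}
Schauder estimates then give convergence in $C^\infty$.
\end{proof}

The next proof is a variant of the Bergman kernel iterations of Tsuji \cite{Ts} and Berman \cite{Ber}. We apply a single step of the iteration to an envelope.

\begin{prop}\label{psh}
After base change by any holomorphic disc $\Delta\rightarrow N$, the function $\varphi$ is $\theta$-psh on $\X^*$.
\end{prop}

\begin{proof}
Over the disc, $\X^*$ is a Stein manifold, being the complement of a relatively ample divisor. Choose $C_1$ with $\varphi+v+C_1\geq2n+1$. For $0<\epsilon<1/2$, put
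\[
\Theta_\pm=\varphi\pm\epsilon(\varphi+v+C_1).
\]
On each fibre $\theta_{\Theta_\pm}=(1\pm\epsilon)\omega_t$, and
\[
\log\frac{\theta_{\Theta_\pm}^n}{e^{\Theta_\pm}\mu_t}=n\log(1\pm\epsilon)\mp\epsilon(\varphi+v+C_1).
\]
This is at most $-\epsilon$ for $\Theta_+$, and at least $\epsilon$ for $\Theta_-$.

Let $\mathcal F$ be the set of $\theta$-psh functions $u\leq\Theta_+$ on $\X^*$ that are bounded above on each fibre. It contains $\underline\varphi$. Let $C_2$ be the supremum of $\Theta_+$ on $\Omega\times N$ plus the constant in (\ref{sup}). Every member of $\mathcal F$ is at most $C_2$. Since $\Theta_+$ is continuous, $\mathcal F$ has a largest member $\Psi$.

Choose $R$ so large that $W=\{v\leq R\}$ contains $\Omega\times\Delta$, and that outside $W$ we have $\Theta_+\geq C_2$ and $\Theta_-\leq\underline\varphi$. By Proposition \ref{cont}, (\ref{berg}) holds uniformly on $W$ for $\Theta_\pm$. So we can fix $l$ such that
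\[
\T_l\Theta_+\leq\Theta_+,\qquad\T_l\Theta_-\geq\Theta_-\qquad\mbox{on }W .
\]
By Theorem \ref{OT}, $\T_l\Psi$ is $\theta$-psh on $\X^*$. It is bounded above on each fibre, by Lemma \ref{cover}(iii) and $\Psi\leq C_2$. On $W$ it is at most $\T_l\Theta_+\leq\Theta_+$, so by (\ref{sup}) it is at most $C_2$ everywhere. Therefore $\T_l\Psi\in\mathcal F$, and $\T_l\Psi\leq\Psi$.

Let $c_*=\sup(\Theta_--\Psi)$, which is finite. On $W$,
\[
\Psi\geq\T_l\Psi\geq\T_l(\Theta_--c_*)\geq\Theta_--(1-1/l)c_* ,
\]
and outside $W$ we have $\Psi\geq\Theta_-$. This forces $c_*\leq0$. Hence $\Theta_-\leq\Psi\leq\Theta_+$. Letting $\epsilon\rightarrow0$, we see that $\varphi$ is a locally uniform limit of $\theta$-psh functions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Each smooth point of $X_b$ lies in $\X^*$ for a suitable choice of $s_0,\dots,s_n$. So the first assertion follows from Propositions \ref{cont} and \ref{psh}. Now apply Proposition \ref{en} with all $u_j=\varphi$. It shows that $\psi$ is continuous on $N$ and subharmonic on every holomorphic disc.
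\end{proof}

\section{Strict positivity of the Weil--Petersson current}

Throughout this section $l=mk$, and $k$ is so large that $\I\otimes L^k$ is globally generated and $\pi_*L^k$ is locally free and commutes with base change. On $\Omega'\times N$ we write sections of $L^k$ as $U=f\,dz^{\otimes l}$, so that $|U|_\KE^2=|f|^2e^{-lH}$ with $H$ as in (\ref{local}). The $L^2(\Omega)$-norm of $U$ on a fibre means that of $f$.

Let $\{e_i\}$ be a frame of $\pi_*L^k$ near $b$. Since $\Omega$ meets every component of the reduced variety $X_b$, for $t$ near $b$ we have
\begin{equation}\label{norms}
C^{-1}\sum|c_i|^2\leq\Big\|\sum c_ie_i(t)\Big\|^2_{L^2(\Omega)}\leq C\sum|c_i|^2 .
\end{equation}

Let $\gamma:\Delta\rightarrow N$ be a holomorphic disc with coordinate $\tau$, and pull back the family. Then $H$ is continuous and psh on $\Omega'\times\Delta$, hence lies in $W^{1,2}_{loc}$. By (\ref{local}) and Proposition \ref{cont}, the differences $H(\cdot,\tau)-H(\cdot,\tau')$ solve linear uniformly elliptic equations whose coefficients are locally bounded in every $C^j$. Interior estimates for the difference quotients show that
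\begin{equation}\label{sob}
\tau\mapsto H(\cdot,\tau)\quad\mbox{lies in }W^{1,2}_{loc}(\Delta;W^{j,2}(\Omega))\mbox{ for every }j .
\end{equation}
Write $\dot H=\partial H/\partial\tau$. We call $\tau$ a {\em good point} if
\begin{itemize}
\item[(a)] it is an $L^2$-Lebesgue point of $\dot H$ with values in $W^{j,2}(\Omega)$, for every $j$;
\item[(b)] the derivative of (\ref{local}), $H^{\bar\beta\alpha}\dot H_{\alpha\bar\beta}=\dot H$, holds at $\tau$;
\item[(c)] the limit $\Lambda(\tau)=\lim_{r\rightarrow0}r^{-2}\int_{\tau+\Delta_r}dd^c(\psi\circ\gamma)$ exists and is finite.
\end{itemize}
Almost every point is good. At a good point, the horizontal lift of Siu and Schumacher (c.f. \cite{Sch}) is defined on $\Omega$ by
\[
Y=\partial_\tau+Y^\alpha\partial_\alpha,\qquad Y^\alpha=-H^{\bar\beta\alpha}\dot H_{\bar\beta}.
\]
The K\"ahler condition gives $\partial_\alpha(e^HH^{\bar\beta\alpha})=0$. With (b), this gives $\partial_\alpha Y^\alpha=-YH$. So the covariant derivative and the Lie derivative along $Y$ coincide, and we put
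\begin{equation}\label{delta}
\delta U=(Yf-lf\,YH)\,dz^{\otimes l}=(Yf+lf\,\partial_\alpha Y^\alpha)\,dz^{\otimes l}.
\end{equation}

\begin{lm}\label{lower}
Let $U$ be a holomorphic section with $G=|U|^2_\KE<M$ on an open subset of $\Omega\times\Delta$, where $M$ is a constant. On this subset,
\[
\Big(\theta_\varphi+\frac{dd^cG}{lM}\Big)\wedge\theta_\varphi^n\ \geq\ \frac{|\delta U|^2_\KE}{2\pi lM}\;\omega_\tau^n\wedge\sqrt{-1}\,d\tau\wedge d\bar\tau .
\]
\end{lm}

\begin{proof}
We have $\theta_\varphi=dd^cH$. First let $H$ be any smooth psh function which is strictly psh in $z$, and define $\delta$ by the first expression in (\ref{delta}). With $\vartheta=\partial f-lf\partial H$,
\[
dd^cG=\frac{\sqrt{-1}}{2\pi}e^{-lH}\vartheta\wedge\bar\vartheta-lG\,dd^cH .
\]
Completing the square gives
\[
dd^cH\geq\frac{\sqrt{-1}}{2\pi}H_{\alpha\bar\beta}\,(dz_\alpha-Y^\alpha d\tau)\wedge\overline{(dz_\beta-Y^\beta d\tau)} .
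\]
Since $G<M$ and $\vartheta(Y)=Yf-lf\,YH$, the inequality follows. The same formulas show that $H+G/(lM)$ is psh.

In general, we mollify $H$ in $\tau$. The mollified functions are smooth and psh, and they converge locally uniformly together with their $z$-derivatives. So the left sides converge weakly by \cite{BT}. The right sides converge in $L^1_{loc}$ by (\ref{sob}).
\end{proof}

The following is the main estimate.

\begin{prop}\label{key}
For every $U\in I_k$ there are a neighborhood $N_U$ of $b$ and a constant $C_U$ with the following property. For every holomorphic disc $\gamma$ and every good point $\tau$ with $t=\gamma(\tau)\in N_U$, there is $S\in H^0(X_t,L^k)$ such that
\[
\|\delta U-S\|^2_{L^2(\Omega)}\leq C_U\,\Lambda(\tau).
\]
\end{prop}

\begin{proof}
Take $N_U$ open and so small that (\ref{norms}) holds on it. We may assume that the good point is $0$. Constants below do not depend on $\gamma$ or on the small radius $r$.

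For a section $U'$, write $\|U'\|_\tau^2=\int_{X_\tau^*}|U'|^2_\KE\,\omega_\tau^n$. This is the $L^2$-norm on $K\otimes K^{l-1}$, where $K^{l-1}$ has the K\"ahler--Einstein metric. That metric is semipositive by Proposition \ref{psh}. By Theorem \ref{OT} and Corollary \ref{bounded}, $U|_{X_0^*}$ has an extension $U_r$ to $\X^*$ over $\Delta_r$ with
\begin{equation}\label{ext}
\frac1{\pi r^2}\int_{\Delta_r}\|U_r\|_\tau^2\leq\|U\|_0^2\leq C .
\end{equation}
By Lemma \ref{cover}(iii) and $\varphi\leq C$, the restriction of $U_r$ to $X_\tau^*$ lies in $H^0(X_\tau,L^k)$ for almost every $\tau$. Evaluating along suitable local sections of $\X^*\rightarrow\Delta_r$, we see that $U_r=\sum c_i(\tau)e_i$ with $\mathbf c=(c_i)$ holomorphic. By (\ref{norms}), (\ref{ext}) and the mean value inequality, $|\mathbf c|\leq C$ on $\Delta_{r/2}$.

Put $G=|U_r|_\KE^2$. By this bound and Corollary \ref{bounded}, there is a constant $M$, independent of $\gamma$ and $r$, such that
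\begin{equation}\label{M}
G<M\quad\mbox{on }X_0^*\mbox{ and on }\Omega\times\Delta_{r/2}.
\end{equation}
We have no such bound elsewhere, so we truncate. Let $\chi(x)=e^x$ for $x\leq0$ and $\chi(x)=1+x$ for $x\geq0$. Define
\[
\Psi=\varphi+\frac1l\,\chi\big(\log(G/M)\big).
\]
The function $(x,y)\mapsto y+\chi(x-y)$ is convex and non-decreasing in each variable, and lies between $y$ and $1+\max\{x,y\}$. Take $x=\log(|U_r|_h^2/M)$ and $y=l\varphi$. It follows that $\Psi$ is continuous and $\theta$-psh. Over each smaller disc it satisfies (\ref{class}) for some $a$. By Proposition \ref{en}, the function
\[
\E(\tau)=\E_\tau(\varphi,\dots,\varphi,\Psi)=\psi(\gamma(\tau))+\frac1l\int_{X_\tau^*}\chi\big(\log(G/M)\big)\,\omega_\tau^n
\]
is continuous and subharmonic on $\Delta_r$.

The last term lies between $0$ and $\|U_r\|_\tau^2/(lM)$. By (\ref{M}), it equals $\|U\|_0^2/(lM)$ at $\tau=0$. So by (\ref{ext}) its mean value over $\Delta_r$ is at most its value at $0$. Jensen's formula and (c) now give
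\[
c\int_{\Delta_{r/2}}dd^c\E\leq\frac1{\pi r^2}\int_{\Delta_r}\E-\E(0)\leq\frac1{\pi r^2}\int_{\Delta_r}\psi\circ\gamma-\psi(\gamma(0))\leq Cr^2\big(\Lambda(0)+o(1)\big)
\]
as $r\rightarrow0$. On $\Omega\times\Delta_{r/2}$ we have $\Psi=\varphi+G/(lM)$. Hence Proposition \ref{en}(ii) and Lemma \ref{lower} imply
\begin{equation}\label{avg}
\frac1{r^2}\int_{\Delta_{r/2}}\|\delta U_r\|^2_{L^2(\Omega)}\leq C\Lambda(0)+o(1).
\end{equation}

Let $P_\tau$ be the orthogonal projection of $L^2(\Omega)$ onto the orthogonal complement of $H^0(X_\tau,L^k)$. It is continuous in $\tau$ by (\ref{norms}). Define a linear map $\mathbf B(\tau)$ by $\mathbf B(\tau)\mathbf c=P_\tau\sum c_i\,\delta e_i$. Since $\delta U_r=\sum c_i'e_i+\sum c_i\,\delta e_i$, we have
\[
\mathbf B(\tau)\mathbf c(\tau)=P_\tau\,\delta U_r,\qquad\mbox{and likewise}\qquad\mathbf B(0)\mathbf c(0)=P_0\,\delta U .
\]
By (a), $0$ is an $L^2$-Lebesgue point of $\mathbf B$. As $\mathbf c$ is bounded independently of $r$, (\ref{avg}) gives
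\[
\frac1{r^2}\int_{\Delta_{r/2}}\|\mathbf B(0)\mathbf c(\tau)\|^2\leq C\Lambda(0)+o(1).
\]
The integrand is subharmonic in $\tau$, and its value at $0$ is $\|P_0\,\delta U\|^2$. Letting $r\rightarrow0$ completes the proof.
\end{proof}

We turn to the central fibre $X=X_b$. Let $X^\circ=X_b^*\cap\{s_0\neq0\}$. Near $X^\circ$ the map $(z,t):\X\rightarrow\C^n\times B$ is \'etale. Let $\xi\in T_bB$, and let $Z^1,\dots,Z^n$ be regular algebraic functions on $X^\circ$. For a local holomorphic function $f$ on $\X$, define on $X^\circ$
\begin{equation}\label{der}
\delta_\infty f=\xi f+Z^\alpha\partial_\alpha f .
\end{equation}
Extend $\delta_\infty$ to relative forms by the Leibniz rule and $\delta_\infty(df)=d(\delta_\infty f)$. This rule does not depend on coordinates, and on $L^k$ it has the form of the second expression in (\ref{delta}).

\begin{prop}\label{rigid}
Assume that $\delta_\infty U$ extends to an element of $H^0(X,L^k)$ for all large $k$ and all $U\in I_k$. Then $\xi$ induces the trivial first order deformation of $X$. If $\xi=0$, then all $Z^\alpha=0$.
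\end{prop}

\begin{proof}
In this proof we write $\delta$ for $\delta_\infty$. We show that $\delta$ maps $\OO_\X$ into $\OO_X$.

{\em Step 1.} Work near a point of $X$ where $e\in H^0(\X,L)$ does not vanish. For $U\in I_k$ and $s\in H^0(\X,L)$, the section $U\delta s=\delta(Us)-s\,\delta U$ is regular on $X$. It follows that $\delta(U/e^k)$ and $(U/e^k)\,\delta(s/e)$ are regular. The functions $U/e^k$ generate $\I$, and the functions $s/e$ together with $t$ embed $\X$ locally. By the chain rule, for holomorphic germs,
\begin{equation}\label{ideal}
\delta u\in\OO_X\quad\mbox{and}\quad u\,\delta f\in\OO_X\qquad(u\in\I,\ f\in\OO_\X).
\end{equation}
In particular, $\delta$ is regular at the smooth points of $X$.

{\em Step 2.} At a node, the Morse lemma with parameters writes $\X$ as $\{xy=g(w,t)\}$, where $w\in\C^{n-1}$ and $g(w,b)=0$. Since $\Sigma\subset\{x=y=0\}$, we have $x,y\in\I$. For $f\in\OO_\X$, the function $x\,\delta f\in\OO_X$ vanishes on the branch $\{x=0\}$. It is therefore divisible by $x$ on the branch $\{y=0\}$. So $\delta f$ is holomorphic on that branch, and by symmetry on the other.

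Applying $\delta$ to the equation gives $x\,\delta y+y\,\delta x=(\xi g)(w)$. Setting $x=y=0$ shows that $\xi g=0$. Hence $\delta x=0$ on $\{x=0\}$ and $\delta y=0$ on $\{y=0\}$. Both functions lie in $\OO_X$ by (\ref{ideal}), so they vanish along the double locus. Thus on the two branches,
\[
\delta=\xi+x\alpha_1\partial_x+\beta_1\cdot\partial_w,\qquad\delta=\xi+y\alpha_2\partial_y+\beta_2\cdot\partial_w,
\]
with holomorphic $\alpha_i,\beta_i$. The form $e_0=x^{-1}dx\wedge dw=-y^{-1}dy\wedge dw$ generates $\omega_{\X/B}$. On the first branch,
\begin{equation}\label{div}
\delta e_0/e_0=x\,\partial_x\alpha_1+{\rm div}_w\,\beta_1,
\end{equation}
and similarly on the second. So for every local function $f$, and every local generator $e$ of $L$, the functions $\delta f$ and $\delta e/e$ are regular on $X^\nu$ in codimension one. By normality they are regular on $X^\nu$.

{\em Step 3.} We claim that $\beta_1=\beta_2$ on the double locus. There is nothing to prove if $n=1$. Otherwise the differences $(\beta_1-\beta_2)\cdot\partial_w$, on the first copy of the double locus, and their negatives on the second copy, define a rational vector field $\Xi$ on $D^\nu$. Let $\mathcal L_\Xi$ be its Lie derivative. For $f$ and $e$ as above, Step 2 and (\ref{div}) give
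\begin{equation}\label{jump}
\Xi f=(1-\iota^*)\big(\delta f|_{D^\nu}\big),\qquad\frac{\mathcal L_\Xi({\rm Res}\,e)}{{\rm Res}\,e}=(1-\iota^*)\Big(\frac{\delta e}e\Big|_{D^\nu}\Big).
\end{equation}
The right sides are regular on $D^\nu$.

Let $P\subset D^\nu$ be a prime divisor, with coefficient $c_P\geq0$ in $\Diff$. The map $P\rightarrow X$ is finite, hence generically an immersion. So at a general point of $P$ there are coordinates $(u,u')$ on $D^\nu$ such that $P=\{u=0\}$ and the functions $u'$ are pulled back from $\X$. By (\ref{jump}), $\Xi u'$ is regular. Up to a unit, ${\rm Res}\,e=u^{-mc_P}(du\wedge du')^{\otimes m}$. Suppose that $\Xi u$ has order $j\leq0$ along $P$, with leading coefficient $\rho(u')\neq0$. Then
\[
\frac{\mathcal L_\Xi({\rm Res}\,e)}{{\rm Res}\,e}=m(j-c_P)\,\rho(u')\,u^{j-1}+O(u^j).
\]
This is regular, so $j=c_P=0$. Therefore $\Xi$ is regular in codimension one and tangent to the components of $\Diff$. As $D^\nu$ is normal and projective, $\Xi$ generates a one-parameter group of automorphisms of $(D^\nu,\Diff)$. The automorphism group is finite, so $\Xi=0$. This proves the claim.

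{\em Step 4.} By Steps 2 and 3, $\delta x$, $\delta y$ and $\delta w$ lie in $\OO_X$ at every node. So $\delta(\OO_\X)\subset\OO_X$ in codimension one, and hence everywhere, because $X$ is $S_2$. The ring map $f\mapsto f|_X+\varepsilon\,\delta f$ defines a morphism $X\times{\rm Spec}\,\C[\varepsilon]/(\varepsilon^2)\rightarrow\X$ covering $\xi$. By flatness, it is an isomorphism onto the deformation induced by $\xi$. If $\xi=0$, then $\delta$ is a global vector field on $X$, and it vanishes because ${\rm Aut}(X)$ is finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
For every disc $\gamma$, the measure $dd^c(\psi\circ\gamma)$ is positive, so it dominates its absolutely continuous part. It therefore suffices to find $c>0$ such that $\Lambda\geq c|\gamma'|^2$ at all good points of all discs near $b$.

Suppose that there is no such $c$. After affine changes of parameter, there are discs $\gamma_j$, each having $0$ as a good point, such that
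\[
t_j=\gamma_j(0)\rightarrow b,\qquad|\gamma_j'(0)|=1,\qquad\Lambda_j(0)\rightarrow0 .
\]
We may assume that $\gamma_j'(0)$ converges to a unit vector $\xi_0$, which lies in $T_bB$. Let $Y_j$ and $\delta_j$ be the corresponding lifts and derivatives at $0$. By Proposition \ref{key}, for every $U\in I_k$ there are $S_j(U)\in H^0(X_{t_j},L^k)$ with
\begin{equation}\label{small}
\|\delta_jU-S_j(U)\|_{L^2(\Omega)}\rightarrow0 .
\end{equation}

Fix one large $k$, and put $U_i=\sigma s_0^{k-\kappa-1}s_i\in I_k$ for $0\leq i\leq n$. Then $U_0$ has no zero on $X^\circ$, and $U_\alpha=z_\alpha U_0$. By the Leibniz rule,
\begin{equation}\label{Y}
Y_j^\alpha=(\delta_jU_\alpha-z_\alpha\delta_jU_0)/U_0 .
\end{equation}
Let $M_j=1+\max_i\|S_j(U_i)\|_{L^2(\Omega)}$. By (\ref{norms}), we may pass to a subsequence such that $M_j^{-1}\rightarrow\lambda$ and $S_j(U_i)/M_j\rightarrow S^i\in H^0(X,L^k)$. Then
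\begin{equation}\label{one}
\lambda+\max_i\|S^i\|_{L^2(\Omega)}=1 .
\end{equation}
By (\ref{small}) and (\ref{Y}), $Y_j^\alpha/M_j$ converges in $L^2(\Omega)$ to
\[
Z^\alpha=(S^\alpha-z_\alpha S^0)/U_0,
\]
which is regular on $X^\circ$. Define $\delta_\infty$ by (\ref{der}) with $\xi=\lambda\xi_0$.

Now let $U\in I_{k'}$ for any large $k'$. The second expression in (\ref{delta}) shows that $\delta_jU/M_j\rightarrow\delta_\infty U$ as distributions on $\Omega$. By (\ref{small}), $S_j(U)/M_j$ has the same limit. The latter sections are bounded. Otherwise we could normalize them and obtain a non-zero element of $H^0(X,L^{k'})$ vanishing on $\Omega$. Hence $\delta_\infty U$ agrees on $\Omega$ with an element of $H^0(X,L^{k'})$. Since $\Omega$ meets every component of $X^\circ$, they agree on $X^\circ$.

Proposition \ref{rigid} and the hypothesis of the theorem give $\xi=0$, so $\lambda=0$. The same proposition then gives $Z^\alpha=0$. Thus $S^i=\delta_\infty U_i=0$ for all $i$, which contradicts (\ref{one}).
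\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Given a point of $\Mb$, take an affine \'etale chart of the moduli stack through it. Let $B\subset\C^d$ be the reduction of the chart, and let $b\in B$ lie over the given point. The tangent space of the chart at $b$ injects into the space of first order deformations of $X_b$. So Theorems \ref{t2} and \ref{t3} apply to the family over $B$.

Near $b$, the moduli map $\mathfrak q:B\rightarrow\Mb$ is finite and surjects onto a neighborhood of $\mathfrak q(b)$. A local potential $\bar\psi$ of $h_\WP$ on $\Mb$ pulls back to $\psi$ plus a pluri-harmonic function. So $\bar\psi$ is continuous. Let $\psi_\FS$ be a local potential of $\omega_\FS$. The components of $\mathfrak q$ extend holomorphically to a ball in $\C^d$, so $C|t|^2-\psi_\FS\circ\mathfrak q$ is psh near $b$. By Theorem \ref{t3}, $(\bar\psi-c\,\psi_\FS)\circ\mathfrak q$ is psh near $b$ for some $c>0$.

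Every holomorphic disc near $\mathfrak q(b)$ lifts locally to $B$ after a ramified covering. Hence $\bar\psi-c\,\psi_\FS$ is psh near $\mathfrak q(b)$. Since $\Mb$ is compact, one constant $c$ works everywhere.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c1}]
Near such a point $t$, the function $\psi$ is smooth. By \cite{FS} and \cite{Sch}, its Levi form at $\xi$ is a fixed positive multiple of $\int_{X_t}|\mathrm{KS}(\xi)|^2\omega_t^n$. Theorem \ref{t3} bounds this Levi form from below by $c|\xi|^2$.
\end{proof}

\end{document}
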